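\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,total={6in,8in}]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\LL}{\mathcal L}
\newcommand{\xx}{\mathsf x}
\newcommand{\yy}{\mathsf y}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}
\title{On the entanglement growth in random CNOT circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Nahum, Ruhman, Vijay and Haah predicted that the entanglement entropy in a one-dimensional random quantum circuit has Kardar--Parisi--Zhang fluctuations. We prove this for the von Neumann entropy in random CNOT circuits on qubits, and on qudits of any prime power dimension. The entropy grows at an explicit speed and fluctuates at order $t^{1/3}$ on the spatial scale $t^{2/3}$. For generic initial states that factorize over blocks of logarithmic length, the limit law is Tracy--Widom GUE. For half-filled product states of $|0\rangle$ and $|+\rangle$, the limit is a sum of two independent KPZ fixed points. The circuit carries two dependent multi-species exclusion processes, and our main step is to show that they decouple. The proof builds on Martin's queue and on its comparison with a free random walk, which Tian used to study convoys.
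\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
A random quantum circuit is a basic model of a noisy quantum system with local interactions. When it acts on an unentangled state of a chain, the entanglement entropy across a cut grows linearly. Nahum, Ruhman, Vijay and Haah \cite{NRVH} predicted that this growth belongs to the Kardar--Parisi--Zhang (KPZ) class: at time $t$ the entropy should have fluctuations of order $t^{1/3}$, correlated over distances of order $t^{2/3}$. They derived this for infinite local dimension, and gave heuristic and numerical evidence for finite dimension. We know of no circuit with finite local dimension for which the prediction has been proved for the von Neumann entropy.

In this work we prove it for circuits of random linear gates. On qubits, these are the gates generated by the two controlled-NOT (CNOT) gates on a bond. We find the speed and the scaling limit of the entropy for generic weakly entangled initial states (Theorem \ref{thm.generic}) and for product states of $|0\rangle$ and $|+\rangle$ (Theorem \ref{thm.product}). We also determine the entanglement of the evolution operator (Theorem \ref{thm.op}).

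The circuit carries two copies of the multi-species asymmetric simple exclusion process (ASEP), and the entropies are expressed through both. The copies are driven by the same gates, and their correlation depends on variables that neither of them records. We show that they nevertheless decouple on the KPZ scale (Theorem \ref{thm.decouple}).

The tool for this comes from Tian's study of the ASEP speed process \cite{Tian}. There the convoy is the set of unused services in Martin's queue \cite{Martin}, and its size is identified with the difference between the queue and a free random walk. We apply this identity to the event that there is \emph{no} unused service. The probability of that event is a duality function for ASEP. Comparison with the free walk then shows that a single jump can affect a later height only if it occurs near the minimum of the walk. This event is rare, and hypercontractivity shows that it is much rarer for both copies at once.

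\subsection{Definitions and main results}
Fix a prime power $d$, let $\F$ be the field with $d$ elements, and put $q=1/d$. Each site of $\Z$ carries a copy of $\mathbb C^d$ with basis $|a\rangle$, $a\in\F$. We write $|+\rangle=d^{-1/2}\sum_a|a\rangle$.

\begin{definition}
In the random CNOT circuit, each bond $(z,z+1)$ has an independent Poisson clock of rate $1+q$. At each ring, a fresh uniform matrix $\gamma\in GL_2(\F)$ is drawn, and the unitary $|a,b\rangle\mapsto|\gamma(a,b)\rangle$ is applied to the two sites.

We denote by $S_t(x)$ the von Neumann entropy, in base $d$, of the sites $\le x$ at time $t$. The normalized evolution operator is a pure state on an input copy and an output copy of the chain. The operator entanglement $S^\op_t(y,x)$ is the entropy, in this state, of the inputs $\le y$ together with the outputs $\le x$.
\end{definition}

Up to any finite time, infinitely many bonds are silent, and our initial states are products over finite blocks. So these entropies are always those of a finite system.

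For a large parameter $T$ we use the scaling
\begin{equation}\label{scaling}
\sigma_T=2^{-4/3}T^{1/3},\quad \ell_T=2^{1/3}T^{2/3},\quad t=\frac{T\tau}{1-q},\quad x=\lfloor\ell_T\xx\rfloor,\quad y=\lfloor\ell_T\yy\rfloor,
\end{equation}
and we set
\[
\mathcal S_T(\xx,\tau)=\sigma_T^{-1}\bigl(T\tau/2-S_t(x)\bigr).
\]
Let $\LL^+$ and $\LL^-$ be independent directed landscapes \cite{DOV}, and write $\LL^\pm(\yy;\xx,\tau)$ for their values from $(\yy,0)$ to $(\xx,\tau)$. The variables $\chi_1,\chi_1'$ and $\chi_2,\chi_2'$ are independent, with the Tracy--Widom GOE and GUE laws respectively. Convergence of $\mathcal S_T$ is in finite-dimensional distributions on $\mathbb R\times(0,\infty)$.

Our first result concerns generic initial states with little entanglement.

\begin{theorem}\label{thm.generic}
Let $3\log_2T\le L=o(T^{1/3})$. Let the initial state be a product of independent Haar random states on consecutive blocks of $L$ sites. Then
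\[
\mathcal S_T(\xx,\tau)\Rightarrow\sup_{\yy\in\mathbb R}\bigl(\LL^+(\yy;\xx,\tau)+\LL^-(\yy;\xx,\tau)\bigr).
\]
In particular, for $t=T/(1-q)$,
\[
\frac{T/2-S_t(0)}{T^{1/3}}\Rightarrow\frac{\chi_2}{2}.
\]
\end{theorem}

The second result concerns product states over single sites. For $A\subset\Z$, let $\psi_A$ have $|+\rangle$ on $A$ and $|0\rangle$ elsewhere. Its profile $a$ is defined by $a(0)=0$ and $a(z)-a(z-1)=\mathbf 1_A(z)-\frac12$. We say that sets $A=A_T$ have limiting profile $\mathfrak f$ if $\sigma_T^{-1}a(\lfloor\ell_T\yy\rfloor)$ converges locally uniformly to a continuous function $\mathfrak f(\yy)$, and is bounded in absolute value by $C(1+|\yy|)$ uniformly in $T$.

\begin{theorem}\label{thm.product}
Start the circuit from $\psi_A$.
\begin{enumerate}
\item If the sets $A_T$ have limiting profile $\mathfrak f$, then
\[
\mathcal S_T(\xx,\tau)\Rightarrow\sup_{\yy}\bigl(\mathfrak f(\yy)+\LL^+(\yy;\xx,\tau)\bigr)+\sup_{\yy}\bigl(-\mathfrak f(\yy)+\LL^-(\yy;\xx,\tau)\bigr).
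\]
In particular, for $A=2\Z$ and $t=T/(1-q)$, we have $T^{-1/3}(T/2-S_t(0))\Rightarrow(\chi_1+\chi_1')/4$.
\item If $A=\Z_{\le0}$ and $t=T/(1-q)$, then $\sigma_T^{-1}(T/4-S_t(0))\Rightarrow\chi_2$.
\end{enumerate}
\end{theorem}

Thus the predicted exponents hold, but the limit in (1) is a sum of two KPZ fixed points. The third result gives the line tension of the entanglement membrane of \cite{JHN}, with its fluctuations.

\begin{theorem}\label{thm.op}
For $|\alpha|<1$ and $t=T/(1-q)$,
\[
\frac{\frac12(1+\alpha^2)T-S^\op_t(0,\lfloor\alpha T\rfloor)}{(1-\alpha^2)^{2/3}\sigma_T}\Rightarrow\chi_2+\chi_2'.
\]
\end{theorem}

These theorems rest on a statement about exclusion processes, valid for any $q\in(0,1)$. In the multi-species ASEP $w_t$, site $z$ carries a color $w_t(z)$, and $w_0(z)=z$. The colors at $z$ and $z+1$ swap at rate $1$ if they are increasing and at rate $q$ otherwise. The height function is
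\[
H_t(y,x)=\#\{z>x:\ w_t(z)\le y\}.
\]

\begin{definition}\label{def.sep}
Let $w^+,w^-$ be processes adapted to a common filtration, in which distinct bonds never swap simultaneously. Suppose that each bond has predictable rates $r_{11},r_{10},r_{01}$ for a swap in both processes, in $w^+$ only, and in $w^-$ only. The pair is \emph{$\kappa$-separated} if $r^+=r_{11}+r_{10}$ and $r^-=r_{11}+r_{01}$ are the multi-species ASEP rates of $w^+$ and $w^-$, and always $r_{10}+r_{01}\ge\kappa$.
\end{definition}

\begin{theorem}\label{thm.decouple}
Let $q\in(0,1)$ and $\kappa>0$. There is $c>0$ with the following property. Let $(w^+,w^-)$ be $\kappa$-separated, with height functions $H^\pm$. Let $\alpha<1$, and take points with $t_i\le T$ and $|x_i-y_i|\le\alpha(1-q)t_i$ for $i\le k$. Let $F^\pm$ be a bounded function of $(H^\pm_{t_i}(y_i,x_i))_{i\le k}$ that is $1$-Lipschitz in each variable. Then for large $T$,
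\[
|\Cov(F^+,F^-)|\le C\,T^{2/3-c},\qquad C=C(q,\kappa,\alpha,k).
\]
\end{theorem}

The heights fluctuate at order $T^{1/3}$, so this gives asymptotic independence. It also shows that ASEP is noise sensitive, because resampling a fixed fraction of the clock rings produces a separated pair.

\begin{remark}
The proofs apply to every R\'enyi entropy of order in $[0,2]$. They do not cover Haar random gates or uniform Clifford gates, for which the prediction of \cite{NRVH} remains open. They also do not give Theorem \ref{thm.generic} with blocks of bounded length.
\end{remark}

\subsection{Related work}
In \cite{NRVH}, the entropy at infinite local dimension, and the zeroth R\'enyi entropy for generic gates, are identified with a minimal cut. The same paper describes Clifford dynamics through the endpoints of stabilizer generators and argues that they move like an exclusion process. Section \ref{sec.end} is an exact version of that picture. The membrane description was developed in \cite{JHN}, and Zhou and Nahum \cite{ZN} supported it with a replica expansion at large $d$. Exact results at finite $d$ include the averaged purity in Haar circuits \cite{NVH} and the entropy in certain dual-unitary models \cite{BKP}. Neither gives KPZ fluctuations.

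The link between $GL_n(\F)$, Hecke algebras and biased shuffles is classical; see \cite{DR,DRS}, and \cite{Buf} for particle systems. It accounts for each of our two ASEPs separately, but not for their joint law. For a single ASEP we use the limit theorems of Tracy and Widom \cite{TW} and of Aggarwal, Corwin and Hegde \cite{ACH1,ACH2}, and the tail estimate of Landon and Sosoe \cite{LS}.

Several techniques are taken from earlier work. The queue is due to Martin \cite{Martin}, and the coupling identity \eqref{coupling} is from \cite{Tian}. Product dualities of the type in Lemma \ref{lem.dual} appear in \cite{CFG}. The label argument in Lemma \ref{lem.compare} is that of Bal\'azs and Sepp\"al\"ainen \cite{BS}. The use of two stationary processes that are independent across a point follows \cite{BBS}. The combination of small influences with hypercontractivity \cite{AG} goes back to Talagrand \cite{Tal} and to Benjamini, Kalai and Schramm \cite{BKS}. For noise sensitivity in last passage percolation, see \cite{GH,AHS}.

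Section \ref{sec.end} constructs the two ASEPs. In Section \ref{sec.queue} we bound the influence of a jump by means of the queue, and in Section \ref{sec.size} we estimate that bound. Section \ref{sec.decouple} proves Theorem \ref{thm.decouple}, and Section \ref{sec.main} proves the results on entanglement.

\section{The endpoint construction}\label{sec.end}
In an ASEP, particles jump right at rate $1$ and left at rate $q$, subject to exclusion. In a \emph{mirror ASEP} the two rates are exchanged.

Let $V$ be the space of finitely supported vectors in $\F^\Z$, with basis $(e_z)$. Let $V_A$ be the subspace supported in $A$; we also write $V_{\le y}$, $V_{>y}$ and so on. Up to time $t$ the circuit acts by $|v\rangle\mapsto|g_tv\rangle$, where $g_t$ is invertible and block diagonal with finite blocks. We write $g[A,B]$ for the submatrix with rows $A$ and columns $B$.

The \emph{right endpoints} of a subspace $C\subset V$ are the sites $\max\operatorname{supp}v$, for $0\ne v\in C$. Left endpoints are defined with the minimum.

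\begin{lemma}\label{lem.gate}
The right endpoints of $g_tV_A$ form an ASEP started from $A$. The left endpoints form a mirror ASEP started from $A$.
\end{lemma}
\begin{proof}
Let $\gamma$ act on $(z,z+1)$, and let $C$ be the current subspace. Endpoints outside the bond do not change. The right endpoints in the bond are those of the projection $W$ of $C\cap V_{\le z+1}$ to the two coordinates. There are $\dim W$ of them, and the gate replaces $W$ by $\gamma W$.

So only the case of a line $W$ matters. The endpoint is then at $z$ after the gate exactly when $\gamma W=\F e_z$. This has probability $1/(d+1)=q/(1+q)$, whatever the past. Multiplying by the clock rate $1+q$ gives the ASEP rates. Left endpoints are symmetric.
\end{proof}

Let $w^+_t(z)$ be the least $y$ such that $z$ is a right endpoint of $g_tV_{\le y}$. Let $w^-_t(z)$ be the greatest $y$ such that $z$ is a left endpoint of $g_tV_{\ge y}$. Both permute the sites of each block of $g_t$.

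\begin{proposition}\label{prop.pair}
The pair $(w^+,w^-)$ is $q(1-q)$-separated. Its height functions satisfy
\begin{equation}\label{ranks}
H_t^+(y,x)=\rank g_t[>x,\le y],\qquad H^-_t(y,x)+x-y=\rank g_t[\le x,>y].
\end{equation}
\end{proposition}
\begin{proof}
Fix a bond. The spaces $W$ associated with $g_tV_{\le y}$ increase with $y$ and pass through exactly one line $u^+$. After a gate $\gamma$, the two colors of $w^+$ are increasing exactly when $\gamma u^+=\F e_z$. Likewise there is a line $u^-$ such that the colors of $w^-$ become increasing exactly when $\gamma u^-=\F e_{z+1}$. Each event has probability $1/(d+1)$, which gives the marginal rates.

Both events occur with probability $0$ if $u^+=u^-$, and with probability $1/(d(d+1))$ otherwise. Hence their two indicators take each of the values $(0,0)$, $(1,0)$, $(0,1)$ with probability at least $(d-1)/(d(d+1))$. Every element of $\{0,1\}^2$ differs from one of these three in exactly one coordinate. So exactly one process swaps at rate at least $(1+q)(d-1)/(d(d+1))=q(1-q)$.

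The first rank counts the right endpoints of $g_tV_{\le y}$ in $(x,\infty)$. The second counts the left endpoints of $g_tV_{>y}$ in $(-\infty,x]$. It therefore equals $\#\{z\le x:w_t^-(z)>y\}=H_t^-(y,x)+x-y$.
\end{proof}

For the initial state $\psi_A$, let $J_t^+(x)$ be the net number of right endpoints that have crossed $(x,x+1)$ to the right. Let $J^-_t(x)$ be the net number of left endpoints that have crossed it to the left. By Lemma \ref{lem.gate} and particle--hole exchange, $J^+$ and $J^-$ are the currents of ASEPs started from $A$ and from its complement.

\begin{proposition}\label{prop.entropy}
The operator Schmidt spectrum is flat, and
\begin{equation}\label{Sop}
S_t^\op(y,x)=H^+_t(y,x)+H^-_t(y,x)+x-y.
\end{equation}
For the initial state $\psi_A$ we have $S_t(x)=J^+_t(x)+J^-_t(x)$, and for every $y$,
\begin{equation}\label{var}
J^\pm_t(x)\le H^\pm_t(y,x)+\frac{x-y}2\pm\bigl(a(x)-a(y)\bigr).
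\end{equation}
\end{proposition}
\begin{proof}
We work in a finite interval bounded by silent bonds. Consider the uniform superposition over a subspace $C$, and split the sites into two parts. Let $C_1,C_2$ be the subspaces of $C$ supported in each part. Distinct cosets of $C_1\oplus C_2$ contribute product vectors that are orthogonal on each side. So the Schmidt spectrum is flat, and the entropy is $\dim C-\dim C_1-\dim C_2$.

For the operator, $C$ is the graph of $g_t$. The entropy is the sum of the two ranks in \eqref{ranks}, which gives \eqref{Sop}.

For $\psi_A$ we have $C=g_tV_A$. Here $\dim C_1$ counts the right endpoints $\le x$ and $\dim C_2$ counts the left endpoints $>x$. These numbers sum to $\dim C$ at time zero, and they have since decreased by $J^+_t(x)$ and $J_t^-(x)$.

Finally, $J^+_t(x)=\rank g_t[>x,A]-|A\cap(x,\infty)|$, and this rank is at most $H^+_t(y,x)+|A\cap(y,\infty)|$. This is \eqref{var} for $J^+$. The bound for $J^-$ follows in the same way from $\rank g_t[\le x,A]$.
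\end{proof}

\section{Martin's queue and the influence of a jump}\label{sec.queue}
In Sections \ref{sec.queue} to \ref{sec.decouple}, $q\in(0,1)$ is arbitrary. The \emph{basic coupling} runs several ASEPs with the same clocks. It preserves the order of configurations, and also the order of height functions up to any fixed additive constant.

\subsection{The queue}
Sites are read from left to right, and each may carry an arrival and a service. An arrival alone increases the queue length $Q$ by one. A service alone is \emph{unused} with probability $q^Q$, and otherwise decreases $Q$ by one. If both or neither are present, $Q$ does not change. Every service that is not unused is a \emph{departure}.

Let $P$ be the free walk whose steps are arrivals minus services, started at the same value as $Q$. The identity used in \cite{Tian} to count the convoy is
\begin{equation}\label{coupling}
\#\{\text{unused services up to }z\}=Q(z)-P(z).
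\end{equation}

\begin{theorem}[\cite{Martin}, Theorem 3.1]\label{thm.martin}
Let $0<\lambda<\mu<1$. Run the stationary queue with independent Bernoulli$(\lambda)$ arrivals and Bernoulli$(\mu)$ services. The joint law of the departures and the services is stationary for two mirror ASEPs in the basic coupling, and the departures are i.i.d.\ Bernoulli$(\lambda)$.
\end{theorem}

Future services are independent of the past. So in this stationary pair, \emph{the lower configuration on $(-\infty,z]$ is independent of the upper configuration on $(z,\infty)$}. For ASEP, left and right are exchanged.

\subsection{The probability of no unused service}
Let $\Omega$ be the countable set of configurations $\eta$ that equal $1$ far to the left and $0$ far to the right. Put $N_\eta(z)=\sum_{i>z}\eta(i)$. Call $z$ \emph{active} for $\eta$ if $\eta(z)\ne\eta(z+1)$.

Let $\xi$ be the reflection of an element of $\Omega$. We regard $\xi$ as the arrivals and $\eta$ as the services. The free walk
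\[
P(z)=N_\eta(z)+\sum_{i\le z}\xi(i)
\]
has steps $\xi(z)-\eta(z)$ and tends to $+\infty$ at both ends. For $k\in\Z$, consider the queue that agrees with $P-k$ far to the left. By \eqref{coupling}, it has no unused service exactly when it agrees with $P-k$ forever. This has probability
\[
D_k(\eta,\xi)=\prod_{z:\ \xi(z)=0,\ \eta(z)=1}\bigl(1-q^{P(z-1)-k}\bigr)_+ ,
\]
which vanishes unless $\min P\ge k$.

\begin{lemma}\label{lem.dual}
Let $\eta_s$ be an ASEP started from $\eta$, and $\xi_s$ a mirror ASEP started from $\xi$. Then $\E D_k(\eta_s,\xi)=\E D_k(\eta,\xi_s)$.
\end{lemma}
\begin{proof}
We compare the two generators on a bond $(z,z+1)$. Put $j=P(z-1)-k$ and write $D_k=BW$, where $W$ collects the factors from $z$ and $z+1$. Swaps on the bond do not change $B$. If $j<0$ then $B=0$, so assume $j\ge0$.

If $z$ is inactive for one of the configurations, a swap in the other does not change $W$. If $z$ is active for both, the values are as follows.
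\[
\begin{array}{c|cccc}
(\eta,\xi)\text{ on the bond}&(10,10)&(01,01)&(10,01)&(01,10)\\ \hline
W&1&1&1-q^j&1-q^{j+1}\\
\text{either generator applied to }W&-q^{j+1}&-q^{j+1}&q^j&q^{j+2}
\end{array}
\]
So the generators agree on $D_k$. Over a bounded time interval, the number of active bonds is at most a constant plus a Poisson variable. We may therefore differentiate $u\mapsto\E D_k(\eta_u,\xi_{s-u})$ for independent processes, and the derivative is zero.
\end{proof}

Let $\eta'$ be $\eta$ with the values at $z$ and $z+1$ exchanged. The \emph{influence} of this jump on the height at $x$, a time $s$ later, is
\[
I^{x,s}_z(\eta)=\bigl|\E N_{\eta'_s}(x)-\E N_{\eta_s}(x)\bigr|.
\]
In the basic coupling the two heights are ordered and differ by at most one. Thus $I_z^{x,s}\le1$, and it is the expected absolute difference of the heights.

\begin{proposition}\label{prop.influence}
Let $\xi_s$ be the mirror ASEP started from $\mathbf 1_{(x,\infty)}$, with $s>0$, and let $P$ be the free walk of $(\eta,\xi_s)$. Define
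\[
\varphi_z^{x,s}(\eta)=\E\bigl[q^{P(z)-\min P};\ z\text{ is active for }\xi_s\bigr]\in(0,1].
\]
Then $I_z^{x,s}\le\varphi^{x,s}_z/(q(1-q))$. Moreover, $f=\varphi_z^{x,s}$ satisfies
\begin{equation}\label{harnack}
f(\tilde\eta)\le q^{-2}f(\eta)\quad\text{whenever }\sup_i|N_{\tilde\eta}(i)-N_\eta(i)|\le1.
\end{equation}
\end{proposition}
\begin{proof}
The bound \eqref{harnack} holds because $P(z)-\min P$ changes by at most two.

For the first claim we may assume that $z$ is active for $\eta$. We have $D_k(\eta,\xi_0)=\theta(N_\eta(x)-k)$, where $\theta(j)=\prod_{i\ge1}(1-q^{j+i})_+$ increases from $0$ to $1$. Hence $\sum_k[\theta(N'-k)-\theta(N-k)]=N'-N$ for all integers $N,N'$. Lemma \ref{lem.dual} gives
\[
I_z^{x,s}(\eta)\le\E\sum_k\bigl|D_k(\eta',\xi_s)-D_k(\eta,\xi_s)\bigr|.
\]

Each term vanishes unless $z$ is active for $\xi_s$. In that case the table bounds it by $Bq^{P(z-1)-k}$. Also $B=0$ unless $k\le P_*:=\min_{i\ne z}P(i)$. So the sum is at most $q^{P(z-1)-P_*}/(1-q)$. Finally, $P(z)-\min P\le P(z-1)-P_*+1$.
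\end{proof}

\section{Asymptotic size of the influences}\label{sec.size}
An event holds \emph{with overwhelming probability} as $u\to\infty$ if its complement has probability $O(u^{-K})$ for every $K$. Put $v(\lambda)=(1-q)(1-2\lambda)$. The \emph{step ASEP} is the ASEP started from $\mathbf 1_{\Z_{\le0}}$.

\subsection{Comparison with stationary processes}
We use the following consequence of the tail estimate of Landon and Sosoe.

\begin{theorem}[\cite{LS}]\label{thm.LS}
Let $X_u$ be a second class particle started at the origin in an ASEP whose other sites are i.i.d.\ Bernoulli$(\lambda)$. For $\epsilon>0$, we have $|X_u-v(\lambda)u|<u^{2/3+\epsilon}$ with overwhelming probability, uniformly for $\lambda$ in compact subsets of $(0,1)$.
\end{theorem}

\begin{lemma}\label{lem.compare}
Let $\eta$ be the step ASEP and $\zeta$ a stationary ASEP of density $\lambda$, in the basic coupling. With overwhelming probability, and with the same uniformity,
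\[
\eta_u\le\zeta_u\ \text{ on }[v(\lambda)u+u^{2/3+\epsilon},\infty),\qquad
\eta_u\ge\zeta_u\ \text{ on }(-\infty,v(\lambda)u-u^{2/3+\epsilon}].
\]
\end{lemma}
\begin{proof}
Start $\zeta^\circ$ from $\zeta_0$ with the origin emptied, and start $\omega$ from $\max(\zeta_0,\eta_0)$. Label the discrepancies between $\omega$ and $\zeta^\circ$ by $0,1,2,\dots$ from right to left, and let $Y_u$ be the position of label $0$. Since $\eta\le\omega$ and $\zeta^\circ\le\zeta$, we have $\eta_u\le\zeta_u$ to the right of $Y_u$.

Adding a particle to $\zeta^\circ_0$ at the origin creates a second class particle $X_u$. It always sits at one of the discrepancies, initially at label $0$. Condition on the trajectory of $(\zeta^\circ,\omega)$. While labels $i$ and $i+1$ occupy adjacent sites, the label of $X$ moves from $i+1$ to $i$ at rate $1$, and from $i$ to $i+1$ at rate $q$. These moves are monotone and preserve the law $(1-q)q^i$.

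Hence $X_u=Y_u$ with conditional probability at least $1-q$, and $\PP(Y_u\ge b)\le\PP(X_u\ge b)/(1-q)$ for all $b$. Theorem \ref{thm.LS} gives the first inequality. The second follows from the symmetry $\eta(i)\mapsto1-\eta(1-i)$.
\end{proof}

\subsection{Persistence of the free walk}
\begin{lemma}\label{lem.persist}
Let $j\in\{1,2\}$ and $0<\beta<(j+1)/2$. Let $X$ be a random walk in $\Z^j$, started at $0$, with step $\pm(\xi^1-\eta,\dots,\xi^j-\eta)$. Here $\eta,\xi^1,\dots,\xi^j$ are independent Bernoulli variables whose parameters are within $4\delta$ of $\rho$. For small $\delta$, large $b$ and $n\ge b\delta^{-2}$,
\[
\PP\bigl(X_i\in[-b,\infty)^j\text{ for all }i\le n\bigr)\le C(b\delta)^\beta+Ce^{-cb},
\]
uniformly for $\rho$ in compact subsets of $(0,1)$.
\end{lemma}
\begin{proof}
Put $\Sigma=\rho(1-\rho)(\mathrm{Id}+\mathbf 1\mathbf 1^{\mathsf T})$ and $Y=\Sigma^{-1/2}(X+2b\mathbf 1)$. The steps of $Y$ are bounded, with mean $O(\delta)$ and second moment matrix $\mathrm{Id}+O(\delta)$. The map $\Sigma^{-1/2}$ sends the positive orthant to a half-line if $j=1$, and to a wedge of opening $\arccos(-1/2)=2\pi/3$ if $j=2$.

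For $j=1$ let $h(Y)=|Y|^\beta$. For $j=2$ let $h(Y)=|Y|^\beta\cos(\beta'\vartheta)$, where $\beta<\beta'<3/2$ and $\vartheta\in[-\pi/3,\pi/3]$ is the angle from the bisector. On the image of the orthant, $h\asymp|Y|^\beta$ and $\nabla^2h\le-c|Y|^{\beta-2}$. By Taylor's formula, the expected increment of $h(Y)$ is at most
\[
-c|Y|^{\beta-2}+C\delta|Y|^{\beta-1}+C|Y|^{\beta-3}.
\]
This is negative while $X\in[-b,\infty)^j$ and $|Y|\le c_0/\delta$, for a small constant $c_0$. By optional stopping, $|Y|$ exceeds $c_0/\delta$ before $X$ leaves $[-b,\infty)^j$ with probability at most $C(b\delta)^\beta$.

In any $\lceil\delta^{-2}\rceil$ steps, $Y$ moves more than $2c_0/\delta$ with probability bounded below, by the Berry--Esseen theorem. So it stays in the ball of radius $c_0/\delta$ for $n$ steps with probability at most $Ce^{-cb}$.
\end{proof}

\subsection{Moments of the influence bound}
\begin{proposition}\label{prop.norm}
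Let $\alpha<1$, $p\in(1,2)$ and $\epsilon'>0$. Let $\eta$ be the step ASEP, let $|x|\le\alpha(1-q)t$, and suppose that $m=\min(u,t-u)\ge t^{1/4}$. Then for large $t$,
\[
\sum_{z\in\Z}\bigl\|\varphi_z^{x,t-u}(\eta_u)\bigr\|_p^2\le C\,m^{-2/(3p)+\epsilon'}.
\]
\end{proposition}
\begin{proof}
Write $\eta=\eta_u$ and $\Psi_z=\varphi^{x,t-u}_z(\eta)$. Let $\xi=\xi_{t-u}$ be the independent mirror ASEP in the definition of $\varphi$. Note that $\|\Psi_z\|_p^2\le\E\Psi_z$. The site $z$ is active for $\xi$ with probability at most $\PP(\mathrm{Poisson}(t)\ge|z-x|)$, so we may discard all $z$ with $|z-x|>3t$.

Define $\rho$ by $v(\rho)t=x$. For a small $\epsilon>0$, put
\[
z_0=v(\rho)u,\qquad\delta=m^{-1/3+2\epsilon},\qquad R=(1-q)\delta m.
\]
For fixed $\nu\ne0$, let $\zeta^\nu$ and $\tilde\zeta^\nu$ be stationary configurations of density $\rho+\nu\delta$, evolved with the clocks of $\eta$ and of $\xi$ respectively. For $s\ge m$ we have $s^{2/3+\epsilon}=o(\delta s)$. So Lemma \ref{lem.compare} and its mirror image give, with overwhelming probability in $t$:
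\begin{equation}\label{sandwich}
\begin{aligned}
&\eta\ge\zeta^\nu\text{ to the left, and }\eta\le\zeta^\nu\text{ to the right, of }z_0-(2\nu+o(1))Ru/m,\\
&\xi\le\tilde\zeta^\nu\text{ to the left, and }\xi\ge\tilde\zeta^\nu\text{ to the right, of }z_0+(2\nu+o(1))R(t-u)/m.
\end{aligned}
\end{equation}
The $o(1)$ terms may differ on the two sides.

\smallskip\noindent\textbf{(1) Sites with $|z-z_0|>6R$.}
Use the pair $(\zeta^{-2},\tilde\zeta^{-1})$ if $m=u$, and $(\zeta^1,\tilde\zeta^2)$ otherwise. By \eqref{sandwich}, to the right of $z_0+5R$ the steps of $P$ dominate i.i.d.\ steps of mean $\delta$. Since $\delta^2R\asymp m^{6\epsilon}$, Hoeffding's inequality gives, for $z>z_0+6R$,
\[
P(z)-\min P\ge P(z)-P(z-\lfloor R\rfloor)\ge\delta R/2\ge m^{1/3}
\]
with overwhelming probability. Reversing the signs of $\nu$ treats $z<z_0-6R$. These sites therefore contribute $O(t^{-K})$ for every $K$.

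\smallskip\noindent\textbf{(2) Sites with $|z-z_0|\le6R$.}
Let $j\in\{1,2\}$ and $b=\lceil\log^2m\rceil$. Take independent copies $\xi^1,\dots,\xi^j$ of $\xi$, with free walks $P^1,\dots,P^j$ built from the same $\eta$. Then
\[
\E\Psi_z^j\le q^b+\PP\bigl(P^i\ge P^i(z)-b\text{ on }[z-R,z+R]\text{ for all }i\le j\bigr).
\]
Choose $(\zeta^{-4},\zeta^4)$, and independently each pair $(\tilde\zeta^{i,-4},\tilde\zeta^{i,4})$, with the stationary joint law from Theorem \ref{thm.martin}. By \eqref{sandwich}, with overwhelming probability these pairs bound $\eta$ and $\xi^i$ from both sides on $[z-R,z+R]$.

Going right from $z$, the steps of $P^i$ are then at most $\tilde\zeta^{i,4}-\zeta^{-4}$. Going left, they are at most $\zeta^4-\tilde\zeta^{i,-4}$. By the observation after Theorem \ref{thm.martin}, the variables used on the right are independent of those used on the left. Since $\lfloor R\rfloor\ge b\delta^{-2}$, Lemma \ref{lem.persist} applies on each side. It gives $\E\Psi_z^j\le C(b\delta)^{2\beta}$ for any $\beta<(j+1)/2$. Thus
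\[
\E\Psi_z\le Cm^{-2/3+C\epsilon},\qquad\E\Psi_z^2\le Cm^{-1+C\epsilon}.
\]
By H\"older's inequality,
\[
\E\Psi_z^p\le(\E\Psi_z)^{2-p}(\E\Psi_z^2)^{p-1}\le Cm^{-(p+1)/3+C\epsilon}.
\]
We raise this to the power $2/p$ and sum over the $O(m^{2/3+2\epsilon})$ sites. Taking $\epsilon$ small proves the claim.
\end{proof}

\section{The proof of Theorem \ref{thm.decouple}}\label{sec.decouple}
With $p=2$, the exponent in Proposition \ref{prop.norm} would give the order $T^{2/3}$ of the variance. Any $p<2$ gains a power of $T$, and separation allows such a $p$.

Write $\eta_u^{\pm,y}=\mathbf 1\{w^\pm_u\le y\}$. This is a shifted step ASEP, Markov in the common filtration $(\mathcal F_u)$, and its height function is $H^\pm_u(y,\cdot)$.

\begin{lemma}\label{lem.hyper}
There is $p=p(q,\kappa)\in(1,2)$ such that, for all $u,y,y'$ and all $f^\pm:\Omega\to(0,1]$ satisfying \eqref{harnack},
\[
\E\bigl[f^+(\eta_u^{+,y})f^-(\eta_u^{-,y'})\bigr]\le\|f^+(\eta_u^{+,y})\|_p\,\|f^-(\eta^{-,y'}_u)\|_p.
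\]
\end{lemma}
\begin{proof}
Let $\theta=1/p$. For $s\le u$, let $M_s^\pm$ be the conditional expectation of $(f^\pm)^p$ at time $u$ given $\mathcal F_s$. By \eqref{harnack} and the basic coupling, a swap on a bond multiplies $M^+$ and $M^-$ by factors $a,b\in[q^4,q^{-4}]$. Both factors equal $1$ on all but finitely many bonds.

Since $M^\pm$ are martingales, the drift of $(M^+M^-)^\theta$ is $(M^+M^-)^\theta$ times the sum over bonds of
\[
G_\theta=r_{11}\bigl((ab)^\theta-1\bigr)+r_{10}(a^\theta-1)+r_{01}(b^\theta-1)-\theta r^+(a-1)-\theta r^-(b-1).
\]
With $X=\sqrt a-1$ and $Y=\sqrt b-1$,
\[
G_{1/2}=-\tfrac12\bigl(r^+X^2+r^-Y^2-2r_{11}XY\bigr).
\]
The quadratic form in brackets has trace at most $2$. Its determinant satisfies
\[
r^+r^--r_{11}^2\ge q\max(r_{10},r_{01})\ge q\kappa/2.
\]
Hence $G_{1/2}\le-\frac{q\kappa}8(X^2+Y^2)$.

For every $\theta$, the function $G_\theta$ and its gradient vanish at $a=b=1$. So $|\partial_\theta G_\theta|\le C(q)(X^2+Y^2)$ for $\theta\in[\frac12,1]$ and $a,b$ in the stated range. Thus $G_\theta\le0$ for some $\theta>\frac12$ that depends only on $q$ and $\kappa$. For this $\theta$, the bounded process $(M^+M^-)^\theta$ is a supermartingale. Comparing times $0$ and $u$ proves the lemma.
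\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.decouple}]
Consider the bounded martingales $\E[F^\pm\mid\mathcal F_u]$, whose initial values are deterministic. By the basic coupling and the Lipschitz assumption, a swap on $(z,z+1)$ at time $u$ changes the martingale by at most $\sum_{i:t_i>u}I^{\pm,i}_{z,u}$, where
\[
I^{\pm,i}_{z,u}=I_z^{x_i,t_i-u}(\eta^{\pm,y_i}_u).
\]
The covariance is the expected sum of the products of simultaneous jumps. Since $r_{11}\le1$,
\[
|\Cov(F^+,F^-)|\le\sum_{i,j}\int_0^{t_i\wedge t_j}\sum_z\E\bigl[I^{+,i}_{z,u}I^{-,j}_{z,u}\bigr]\,du.
\]
Fix $i,j$, and put $m_i=\min(u,t_i-u)$.

Suppose first that $m_i\le T^{1/4}$. The expected number of active bonds of a step ASEP at time $s$ is at most $1+2s$. If $m_i=u$, we use that $I^{+,i}_{z,u}$ vanishes unless $z$ is active for $\eta_u^{+,y_i}$. If $m_i=t_i-u$, we use Proposition \ref{prop.influence} and count the active bonds of $\xi$. In both cases $\sum_z\E I^{+,i}_{z,u}\le C(1+m_i)$. The same holds with $j$ in place of $i$. As influences are at most $1$, the times with $\min(m_i,m_j)\le T^{1/4}$ contribute $O(T^{1/2})$.

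At the remaining times, we bound each influence by Proposition \ref{prop.influence} and apply Lemma \ref{lem.hyper}. The Cauchy--Schwarz inequality in $z$ and Proposition \ref{prop.norm} then give
\[
\sum_z\E\bigl[I^{+,i}_{z,u}I^{-,j}_{z,u}\bigr]\le C(m_im_j)^{-\beta/2},\qquad\beta=\frac2{3p}-\epsilon'.
\]
Since $1<p<2$, we can choose $\epsilon'$ so that $\frac13<\beta<1$. The integral over $u$ is $O(T^{1-\beta})$. The theorem follows with $c=\min(\frac16,\beta-\frac13)$.
\end{proof}

\section{Asymptotics of the entanglement entropy}\label{sec.main}
\subsection{Limit theorems for one ASEP}
In the scaling \eqref{scaling}, put
\[
\LL_T(\yy;\xx,\tau)=\sigma_T^{-1}\Bigl(\frac{T\tau}4-\frac{x-y}2-H_t(y,x)\Bigr).
\]
We recall three known results, written in our normalization.

\begin{theorem}\label{thm.known}
Let $\LL$ be a directed landscape.
\begin{enumerate}
\item \textup{(\cite{TW})} For $|\alpha|<1$ and $t=T/(1-q)$,
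\[
\frac{(1-\alpha)^2T/4-H_t(0,\lfloor\alpha T\rfloor)}{(1-\alpha^2)^{2/3}\sigma_T}\Rightarrow\chi_2.
\]
\item \textup{(\cite{ACH1})} $\LL_T\Rightarrow\LL$, jointly for finitely many $\tau>0$ and locally uniformly in $(\yy,\xx)$.
\item \textup{(\cite{ACH2})} If $J$ is the current of an ASEP whose initial sets have limiting profile $\mathfrak f$, then
\[
\sigma_T^{-1}\bigl(T\tau/4+a(x)-J_t(x)\bigr)\Rightarrow\sup_\yy\bigl(\mathfrak f(\yy)+\LL(\yy;\xx,\tau)\bigr).
\]
\end{enumerate}
\end{theorem}

Define $\LL_T^\pm$ from $H^\pm$. By Proposition \ref{prop.pair} and Theorem \ref{thm.decouple}, bounded Lipschitz functions of finitely many values of $\LL^+_T$ and of $\LL^-_T$ have covariance $O(T^{-c})$. Together with part (2), this gives
\begin{equation}\label{joint}
(\LL_T^+,\LL_T^-)\Rightarrow(\LL^+,\LL^-),
\end{equation}
in the same sense as in (2), with independent limits.

\begin{proof}[Proof of Theorem \ref{thm.op}]
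Apply Theorem \ref{thm.known}(1) to both heights in \eqref{Sop}. The two limits are independent by Theorem \ref{thm.decouple}. The centering is $(1-\alpha)^2T/2+\alpha T=(1+\alpha^2)T/2$.
\end{proof}

\subsection{Product states}
\begin{proof}[Proof of Theorem \ref{thm.product}]
\textbf{(1)} Put $Z_T^\pm=\sigma_T^{-1}(T\tau/4\pm a(x)-J_t^\pm(x))$, so that $\mathcal S_T=Z_T^++Z_T^-$. Inequality \eqref{var} reads
\begin{equation}\label{varscaled}
Z_T^\pm\ge\pm\sigma_T^{-1}a(y)+\LL_T^\pm(\yy;\xx,\tau)\qquad\text{for all }\yy.
\end{equation}
Let $Y^\pm_{T,n}$ be the maximum of the right side over $\yy\in2^{-n}\Z\cap[-n,n]$. By Theorem \ref{thm.known}, $Z^\pm_T$ and $Y^\pm_{T,n}$ have the same limit law as $T\to\infty$ and then $n\to\infty$, namely that of $\sup(\pm\mathfrak f+\LL^\pm)$.

In that limit, the nonnegative variable $\arctan Z_T^\pm-\arctan Y_{T,n}^\pm$ therefore has mean tending to zero. By tightness, $Z_T^\pm-Y_{T,n}^\pm\to0$ in probability. The joint limit of the variables $Y^\pm_{T,n}$, over finitely many $(\xx,\tau)$, is given by \eqref{joint}. This proves the convergence.

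For $A=2\Z$ we have $\mathfrak f=0$, and $\sup_\yy\LL^\pm(\yy;0,1)$ has the law of $2^{-2/3}\chi_1$ \cite{Joh}.

\smallskip\noindent\textbf{(2)} Here $J^+_t(0)=H^+_t(0,0)$, so by Theorem \ref{thm.known}(1) it suffices to show that $J^-_t(0)$ is tight. The left endpoints form a mirror ASEP started from $\Z_{\le0}$. Its states are the partitions $\lambda$ that record the particle displacements, and $q^{|\lambda|}$ is a summable reversible measure. Hence $\PP(\lambda_t=\lambda)\le q^{|\lambda|}$ for all $t$. Since $|J^-_t(0)|\le|\lambda_t|$, the claim follows.
\end{proof}

\subsection{Generic states}
We first prove the membrane formula of \cite{JHN} for this circuit, with an explicit error.

\begin{proposition}\label{prop.membrane}
Take the Haar block state of Theorem \ref{thm.generic}, with $2\log_2t\le L\le t$. For large $t$ and any $x$, with probability at least $1-C/t$,
\[
\min_yS^\op_t(y,x)-C\log t\le S_t(x)\le\min_yS^\op_t(y,x)+L.
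\]
\end{proposition}
\begin{proof}
If $y$ is a block boundary, the initial state is a product across $y$. The Schmidt rank at time $t$ is then at most the operator Schmidt rank $d^{S^\op_t(y,x)}$. By \eqref{ranks} and \eqref{Sop}, $S^\op_t(y,x)$ is $1$-Lipschitz in $y$. This proves the upper bound.

For the lower bound we use $S_t(x)\ge-\log_d\tr\varrho^2$, where $\varrho$ is the reduced state on the sites $\le x$.

\smallskip\noindent\textbf{(1) Reduction to a finite chain.}
Gates outside the causal past of the bond $(x,x+1)$ can be moved to the end of the circuit. They do not affect $\tr\varrho^2$ or $S_t^\op(\cdot,x)$. Outside an event of probability $Ce^{-ct}$, this causal past lies within distance $3t$ of $x$.

We may therefore keep only the gates inside the smallest union of blocks containing that range. Shift it to $\{1,\dots,ML\}$, where $M+1\le t$. From now on $V=\F^{ML}$ and $g\in GL_{ML}(\F)$ is the product of these gates.

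\smallskip\noindent\textbf{(2) The purity.}
Let $X^v|s\rangle=|s+v\rangle$ and $Z^{v'}|s\rangle=\omega(v'\cdot s)|s\rangle$, where $\omega$ is a nontrivial additive character of $\F$. Expanding $\varrho$ in this orthogonal basis of operators, and conjugating by the circuit, gives
\[
\tr\varrho^2=d^{-x}\sum_{v\in U,\ v'\in U'}|\langle\psi_0|X^vZ^{v'}|\psi_0\rangle|^2,\qquad U=g^{-1}V_{\le x},\quad U'=g^{\mathsf T}V_{\le x}.
\]
The average of a term over $\psi_0$ has a factor $1/(d^L+1)\le d^{-L}$ for each block on which $(v,v')\ne0$, and a factor $1$ for every other block.

Put $n(y)=\dim(U\cap V_{\le y})$ and $n'(y)=\dim(U'\cap V_{\le y})$. By \eqref{ranks} and \eqref{Sop},
\[
\Theta(y):=n(y)+n'(y)-y=x-S_t^\op(y,x).
\]

For a vector $v$, let $j(v)$ be the last block on which it is nonzero, with $j(0)=0$. Define $A_k(v)$ as a product over the blocks $i<j(v)$ on which $v$ vanishes, with factor $d^{L/2}$ if $i\le k$ and $d^L$ if $i>k$. Suppose that $j(v)$ and $j(v')$ are $j\ge k$, in either order. Then the averaged term is at most $d^{-jL}A_k(v)A_k(v')$. Let $\Sigma(j,k)$ be the sum of $A_k(v)$ over $v\in U$ with $j(v)=j$, and define $\Sigma'$ from $U'$ in the same way. We obtain
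\begin{equation}\label{purity}
\E_{\psi_0}\tr\varrho^2\le d^{-x}\sum_{0\le k\le j\le M}d^{-jL}\bigl(\Sigma(j,k)\Sigma'(k,k)+\Sigma'(j,k)\Sigma(k,k)\bigr).
\end{equation}
So only the separate laws of $U$ and $U'$ are needed.

\smallskip\noindent\textbf{(3) The sums $\Sigma$.}
Each of $U,U'$ is obtained from $V_{\le x}$ by independent uniform gates, applied in reversed time. We claim that its law is invariant under the group $\mathcal B$ of invertible upper triangular matrices. This holds for $V_{\le x}$. If $\gamma$ is a uniform gate on a given bond and $h$ is uniform in $\mathcal B$, then $\gamma h$ is uniform on a group of block triangular matrices that contains $\mathcal B$. The claim follows by induction.

We may thus replace $U$ by $hU$, which leaves $n(\cdot)$ unchanged. For fixed $v$, the coordinates of $hv$ to the left of its right endpoint are independent and uniform. Hence, for $j(v)=j$,
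\[
\E_hA_k(hv)\le(1+d^{-L/2})^M2^{j-k}\le e\,2^{j-k}.
\]
By Markov's inequality and a union bound, with probability $1-O(1/t)$, for all $k\le j$,
\[
\Sigma(j,k)\le t^32^{j-k}d^{n(jL)},\qquad\Sigma'(j,k)\le t^32^{j-k}d^{n'(jL)}.
\]

\smallskip\noindent\textbf{(4) Absorbing the factor $2^{j-k}$.}
By Lemma \ref{lem.gate}, the right endpoints of each of $U,U'$ are distributed as a step ASEP centered at $x$, up to an event of probability $Ce^{-ct}$. Apply Lemma \ref{lem.compare} with $\lambda=\frac13$ and $\lambda=\frac23$, and then Hoeffding's inequality. With probability $1-O(1/t)$, every subinterval of length at least $\frac12\log^2t$ has endpoint density at least $\frac14$ if it lies left of $x$, and at most $\frac34$ if it lies right of $x$.

Put $D=(j-k)L$. The exponent $n(jL)+n'(kL)-jL$ equals both
\[
\Theta(jL)-\bigl(n'(jL)-n'(kL)\bigr)\quad\text{and}\quad\Theta(kL)-\bigl(D-n(jL)+n(kL)\bigr).
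\]
Both brackets are nonnegative. At least half of $(kL,jL]$ lies on one side of $x$. So if $D\ge\log^2t$, one bracket is at least $D/8$, which absorbs $2^{j-k}=2^{D/L}$. If $D<\log^2t$, then $2^{D/L}\le t^C$. The same applies with $U$ and $U'$ exchanged.

On these events \eqref{purity} is at most $t^Cd^{-x+\max\Theta}\le t^Cd^{-\min_yS^\op_t(y,x)}$. Markov's inequality in $\psi_0$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.generic}]
By Proposition \ref{prop.membrane} and \eqref{Sop},
\[
\mathcal S_T(\xx,\tau)=\sup_\yy\bigl(\LL_T^+(\yy;\xx,\tau)+\LL_T^-(\yy;\xx,\tau)\bigr)+o(1)
\]
in probability. By \eqref{joint}, the supremum over any compact set of $\yy$ converges.

To control large $\yy$, choose sets $A_T$ whose profiles are within $1$ of $\sigma_T|y|/\ell_T$. Then \eqref{varscaled} and Theorem \ref{thm.known}(3) show that $\sup_\yy(|\yy|+\LL^+_T(\yy;\xx,\tau))$ is tight. The same holds for $\LL^-_T$, which has the same law. So the supremum over $|\yy|>K$ is at most a tight variable minus $2K$. This proves the convergence.

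By the symmetries and the composition law of the directed landscape \cite{DOV}, the limit at $(\xx,\tau)=(0,1)$ has the law of $\LL^+(0;0,2)$, which is that of $2^{1/3}\chi_2$. Since $2^{1/3}\sigma_T=\frac12T^{1/3}$, the last claim follows.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ACH1} A. Aggarwal, I. Corwin and M. Hegde, Scaling limit of the colored ASEP and stochastic six-vertex models, arXiv:2403.01341.
\bibitem{ACH2} A. Aggarwal, I. Corwin and M. Hegde, KPZ fixed point convergence of the ASEP and stochastic six-vertex models, arXiv:2412.18117.
\bibitem{AHS} D. Ahlberg, M. Hillairet and F. Simenhaus, Noise sensitivity in last-passage percolation, preprint.
\bibitem{AG} R. Ahlswede and P. G\'acs, Spreading of sets in product spaces and hypercontraction of the Markov operator, \emph{Ann. Probab.} 4 (1976).
\bibitem{BBS} M. Bal\'azs, O. Busani and T. Sepp\"al\"ainen, Non-existence of bi-infinite geodesics in the exponential corner growth model, \emph{Forum Math. Sigma} 8 (2020).
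\bibitem{BS} M. Bal\'azs and T. Sepp\"al\"ainen, Order of current variance and diffusivity in the asymmetric simple exclusion process, \emph{Ann. of Math.} 171 (2010).
\bibitem{BKS} I. Benjamini, G. Kalai and O. Schramm, Noise sensitivity of Boolean functions and applications to percolation, \emph{Publ. Math. IH\'ES} 90 (1999).
\bibitem{BKP} B. Bertini, P. Kos and T. Prosen, Entanglement spreading in a minimal model of maximal many-body quantum chaos, \emph{Phys. Rev. X} 9 (2019).
\bibitem{Buf} A. Bufetov, Interacting particle systems and random walks on Hecke algebras, arXiv:2003.02730.
\bibitem{CFG} G. Carinci, C. Franceschini and W. Groenevelt, $q$-Orthogonal dualities for asymmetric particle systems, \emph{Electron. J. Probab.} 26 (2021).
\bibitem{DOV} D. Dauvergne, J. Ortmann and B. Vir\'ag, The directed landscape, \emph{Acta Math.} 229 (2022).
\bibitem{DR} P. Diaconis and A. Ram, Analysis of systematic scan Metropolis algorithms using Iwahori--Hecke algebra techniques, \emph{Michigan Math. J.} 48 (2000).
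\bibitem{DRS} P. Diaconis, A. Ram and M. Simper, Double coset Markov chains, \emph{Forum Math. Sigma} 11 (2023).
\bibitem{GH} S. Ganguly and A. Hammond, Stability and chaos in dynamical last passage percolation, \emph{Commun. Amer. Math. Soc.} 4 (2024).
\bibitem{Joh} K. Johansson, Discrete polynuclear growth and determinantal processes, \emph{Comm. Math. Phys.} 242 (2003).
\bibitem{JHN} C. Jonay, D. A. Huse and A. Nahum, Coarse-grained dynamics of operator and state entanglement, arXiv:1803.00089.
\bibitem{LS} B. Landon and P. Sosoe, Tail estimates for the stationary stochastic six vertex model and ASEP, arXiv:2308.16812.
\bibitem{Martin} J. B. Martin, Stationary distributions of the multi-type ASEP, \emph{Electron. J. Probab.} 25 (2020).
\bibitem{NRVH} A. Nahum, J. Ruhman, S. Vijay and J. Haah, Quantum entanglement growth under random unitary dynamics, \emph{Phys. Rev. X} 7 (2017), 031016.
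\bibitem{NVH} A. Nahum, S. Vijay and J. Haah, Operator spreading in random unitary circuits, \emph{Phys. Rev. X} 8 (2018), 021014.
\bibitem{Tal} M. Talagrand, On Russo's approximate zero-one law, \emph{Ann. Probab.} 22 (1994).
\bibitem{Tian} Y. Tian, On the convoy of the ASEP speed process, arXiv:2512.19897.
\bibitem{TW} C. A. Tracy and H. Widom, Asymptotics in ASEP with step initial condition, \emph{Comm. Math. Phys.} 290 (2009).
\bibitem{ZN} T. Zhou and A. Nahum, Emergent statistical mechanics of entanglement in random unitary circuits, \emph{Phys. Rev. B} 99 (2019), 174205.
\end{thebibliography}
\end{document}
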